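\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Cd}{\mathcal C}
\newcommand{\Tm}{\mathcal T}
\newcommand{\U}{\mathcal U}
\renewcommand{\O}{\mathcal O}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Extreme waves in constant vorticity flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a periodic gravity wave of extreme form, with a stagnation point and a $120^\circ$ corner at the crest, exists for every adverse constant vorticity, every wavelength and every depth, finite or infinite. Its profile is a graph, however strong the vorticity. The main step is a theorem about all symmetric and monotone waves, including self-intersecting ones: if the fluid speed at the crest is less than $g/\omega$, where $\omega$ is the vorticity, then the profile does not overhang. In particular, an extreme wave that is a limit of such waves never overhangs. Constantin, Strauss and V\u{a}rv\u{a}ruc\u{a} had left this possibility open.
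\end{abstract}

\section{Introduction}\label{sec:intro}

We study steady periodic gravity waves on a two dimensional flow of constant vorticity, without surface tension. In an irrotational flow the waves of a given period steepen toward an \emph{extreme wave}, whose crest is a stagnation point and a corner of $120^\circ$ \cite{toland,AFT,plotnikov}. Strong adverse vorticity changes this picture. Computations \cite{SS,TP,DH1,DH2} show that the waves which grow out of a laminar flow become round, overhang, and finally touch themselves. Constantin, Strauss and V\u{a}rv\u{a}ruc\u{a} \cite{CSV} constructed global curves of solutions and conjectured that each ends in a touching wave or in an extreme wave, the latter possibly overhanging.

Overhanging and touching waves are now known to exist. Hur and Wheeler \cite{HW} obtained them for weak gravity by perturbing an exact solution, and Gon\c{c}alves \cite{goncalves} connected them to a laminar flow. D\'avila, del Pino, Musso and Wheeler \cite{DPMW} constructed overhanging solitary waves. Cadiot and Haziot \cite{CH} gave a computer-assisted proof that, for one choice of the parameters, the curve of \cite{CSV} reaches a touching wave.

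Much less is known about extreme waves. V\u{a}rv\u{a}ruc\u{a} \cite{V09} and V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW} determined the local shape of a stagnation point. Kozlov and Lokharu \cite{KL} constructed extreme periodic waves in finite depth for favorable vorticity, without prescribing the wavelength; see also \cite{CSV2,solitary}. To our knowledge, every existence result requires the vorticity to be favorable or weak. When it is strong and adverse, an extreme wave cannot be reached from a laminar flow through unidirectional flows \cite{LW}, and the usual continuation runs into a touching wave. Nevertheless Dyachenko and Hur \cite{DH1,DH2} continued their numerical solutions through `gaps' of self-intersecting profiles. For each vorticity they eventually found an extreme wave, and its profile appeared to be a graph. This evidence is recalled in \cite[Section~3.1]{HW}.

Here we prove that these extreme waves exist for all values of the parameters and that they are graphs. The proof rests on two new estimates. The first is an explicit bound on the curvature of the surface, which prevents overturning near the top of the wave. The second is an inequality for the vertical flux of momentum, which prevents overturning further down if the crest is slow. With these in hand we fix a small crest speed and use the wavelength as the bifurcation parameter. This route never meets the gaps.

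Several ingredients have precedents. The holomorphic function behind the curvature bound is the Hopf differential, which is used for Serrin's problem (zero gravity) in \cite{CFM,HM}. Maximum principles for the pressure and for the slope of the streamlines appear in \cite{V08,SW}. Flow force inequalities go back to the Benjamin--Lighthill theory \cite{benjamin}, and continuation in the wavelength is used in \cite{KL}.

Section~\ref{sec:prelim} states the problem and the results, and Section~\ref{sec:reform} collects the identities that we need. Section~\ref{sec:graph} excludes overhanging, and Section~\ref{sec:exist} constructs the extreme waves. Section~\ref{sec:ext} lists some questions that remain.

\section{Preliminaries and the statement of the results}\label{sec:prelim}

\subsection{Stream function formulation}

In a frame moving with the wave, let the fluid occupy a region $\Omega$ below a free surface $S$, with velocity $(u,v)=(\psi_y,-\psi_x)$. We choose the origin of $y$ so that the Bernoulli constant vanishes. Then
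\begin{equation}\label{eqn:stream}
\nabla^2\psi=-\omega\quad\text{in }\Omega,\qquad
\psi=0\quad\text{and}\quad\tfrac12|\nabla\psi|^2+gy=0\quad\text{on }S.
\end{equation}
In finite depth $\psi$ is constant on a flat bed. In infinite depth $\nabla\psi+(0,\omega y)$ tends to a constant vertical vector as $y\to-\infty$. Let $n$ be the outward normal. We assume throughout that
\[
g>0,\qquad \omega>0,\qquad q:=-\partial_n\psi>0\quad\text{on }S,
\]
except at the crest of an extreme wave. Thus $q$ is the speed on the surface. These signs express that the vorticity is adverse, and they agree with \cite{HW}.

\subsection{Stokes waves and extreme waves}

Let $L=2\ell$ be the wavelength and $h\in(0,\infty]$ the conformal mean depth, as in \cite{CSV,DH1}. Put $d=\pi h/\ell$. The fluid region is the image of the strip $-d<\beta<0$ under a holomorphic map $z=x+iy$ of $\alpha+i\beta$, where $z-\ell(\alpha+i\beta)/\pi$ is bounded and $2\pi$ periodic, $\beta=0$ corresponds to $S$, and $\beta=-d$ to the bed.

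A \emph{Stokes wave} is a smooth solution of \eqref{eqn:stream} for which $z_\alpha\ne0$ on the closed strip, $x$ is odd in $\alpha$, $y$ and $\psi$ are even and $2\pi$ periodic in $\alpha$, and
\[
y_\alpha(\alpha,0)<0\qquad\text{for }0<\alpha<\pi.
\]
We do not ask that $z$ be injective. We regard $\psi$ as a function on the strip and $(x,y)$ as local coordinates there, so the self-intersecting solutions in the gaps are allowed. Stokes waves are real analytic up to the boundary \cite{KN}. The subscripts $c$ and $t$ refer to the crest $\alpha=0$ and the trough $\alpha=\pi$.

An \emph{extreme wave with a graph profile} is a symmetric solution of \eqref{eqn:stream} for which $S=\{y=\eta(x)\}$, where $\eta$ is even, $L$ periodic and Lipschitz, real analytic on $(0,L)$, and
\[
\eta'<0\ \text{ on }(0,L/2),\qquad \eta(0)=0,\qquad \lim_{x\to0^\pm}\eta'(x)=\mp1/\sqrt3 .
\]
The velocity is continuous up to $S$ and vanishes at the crest.

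\subsection{Statement of the results}

\begin{theorem}[Existence of extreme waves]\label{thm:exist}
For every $g>0$, $\omega>0$, $L>0$ and $h\in(0,\infty]$, there is an extreme wave with a graph profile, of minimal period $L$ and conformal mean depth $h$.
\end{theorem}

\begin{theorem}[Obstructions to overhanging]\label{thm:graph}
Every Stokes wave has the following properties.
\begin{enumerate}
\item[\rm(i)] At a point where $S$ has a vertical tangent, $q>\sqrt{20}\,g/\omega$.
\item[\rm(ii)] If $q_c<g/\omega$, then $S$ has no vertical tangent. Hence $S$ is a graph and does not intersect itself.
\end{enumerate}
\end{theorem}

\begin{theorem}[Limiting waves]\label{thm:limit}
Every sequence of Stokes waves with the same $g,\omega,L,h$ and with $q_c\to0$ has a subsequence that converges to an extreme wave with a graph profile. The surfaces converge uniformly, and smoothly away from the crests.
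\end{theorem}

Theorem~\ref{thm:limit} applies, in particular, to any curve of \cite{CSV} with adverse vorticity that approaches stagnation at the crest. So the overhanging extreme wave allowed in the conjecture of \cite{CSV} does not occur. None of the theorems restricts critical layers or interior stagnation points.

\section{Reformulation}\label{sec:reform}

From now on we measure lengths in units of $g/\omega^2$ and speeds in units of $g/\omega$, so that $g=\omega=1$. We work in the half period $R=(0,\pi)\times(-d,0)$, and $S$ denotes its top. We call the side $\alpha=0$ the \emph{axis}. The rest of the boundary is called $\Gamma$. It consists of the bed, if any, and the side $\alpha=\pi$, and it is oriented toward the trough.

\subsection{The velocity and the pressure}

Let
\[
Y=-y,\qquad b=-u,\qquad w=b+iv,\qquad U=u+1,\qquad V=v-x .
\]
Since $u_x+v_y=0$ and $v_x-u_y=1$, the functions $U-iV$ and
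\[
\phi=\phi_1+i\phi_2:=u_y+\tfrac12+iu_x
\]
are holomorphic in $z$, and
\begin{equation}\label{eqn:dw}
dw=i\phi\,dz+\tfrac i2\,d\bar z .
\end{equation}
In infinite depth, $v$ and $\phi+\frac12$ decay exponentially and $u\to+\infty$ as $y\to-\infty$.

The pressure $p=Y-\psi-\frac12|w|^2$ vanishes on $S$ and satisfies
\begin{equation}\label{eqn:p}
dp=-u\,du-v\,dV-U\,dy,\qquad p_y+ip_x=\phi\bar w-1+\tfrac12w,\qquad \nabla^2p=\tfrac12-2|\phi|^2 .
\end{equation}

The maximum principle gives $y_\alpha<0$ in $R$. Hence $z_\alpha=|z_\alpha|e^{-i\theta}$, with $0<\theta<\pi$ in $R$ and between the crest and the trough, and $\theta=0$ on the axis and on $\Gamma$. On $S$ we have $w=qe^{i\theta}$ and $q^2=2Y$. So a vertical tangent is a zero of $b$.

Let $s$ be the arclength from the crest. On $S$ we write
\[
\dot f=q\,\partial_sf,\qquad Df=q\,\partial_nf,\qquad f'=df/dY .
\]
Then $\dot z=\bar w$, $Dz=i\bar w$, $\dot f=vf'$ and $x'=b/v$. Differentiating $|w|^2=2Y$ and using \eqref{eqn:dw}, we find
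\begin{equation}\label{eqn:lambda}
\Im(\phi\bar w^2)=-v,\qquad\text{that is,}\qquad \phi\bar w=1+\lambda w\quad\text{on }S
\end{equation}
for a real function $\lambda$. It follows from \eqref{eqn:dw} and \eqref{eqn:p} that, on $S$,
\begin{equation}\label{eqn:surface}
b'=-\lambda-\tfrac12,\quad \dot\theta=\frac b{q^2}-b',\quad Dv=(\tfrac12-\lambda)v,\quad Dp=-q^2b',\quad \phi_2=\frac{(1+2\lambda b)v}{q^2}.
\end{equation}

\begin{lemma}\label{lem:nodal}
We have $v>0$ in $R$ and on $S$ between the crest and the trough. Moreover, $v_x>0$ on the axis above the bed, including the crest, and $v_x<0$ at the trough. The function $u$ strictly decreases along $\Gamma$. These conclusions also hold for a solution that is not flat and satisfies only $y_\alpha\le0$ on $S$.
\end{lemma}

\begin{proof}
The harmonic function $v$ is nonnegative on $S$, and it vanishes on the axis and on $\Gamma$. So it is positive in $R$. A zero on $S$ between the crest and the trough would have $Dv=0$, against the Hopf lemma. The Hopf lemma also gives $v_x>0$ on the axis, $u_x=-v_y<0$ on the bed, and $u_y=v_x-1<-1$ on $\alpha=\pi$, away from the corners.

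Suppose that $v_x=0$ at the crest. Since $v$ is odd in $x$ and positive in a corner of right angle, its leading term is a nonzero multiple of $x(y-y_c)$. Then $v=O(x^3)$ on $S$ while $Dv$ is of exact order $x$, contradicting \eqref{eqn:surface}. The trough is treated in the same way.
\end{proof}

In particular, smooth even functions on the surface are smooth functions of $Y\in[Y_c,Y_t]$.

\subsection{A momentum flux}\label{sec:flux}

For a constant $\mu>0$, let
\[
r^2=(u+\mu)^2+v^2,\qquad P=\tfrac12r^2+\psi+\mu y,\qquad m=(u+\mu)/v .
\]
Differentiation gives
\begin{equation}\label{eqn:CR}
P_x=v^2m_y,\qquad P_y=-v^2m_x ,
\end{equation}
and it shows that the form $P\,dx+v\,d(\psi+\mu y)$ is closed. Let $M$ be its primitive that vanishes on the axis, and put
\[
\Xi=M-Px+\tfrac13vr^2,\qquad\text{so that}\qquad d\Xi=V\,dP+\tfrac13r^3\,d(v/r).
\]
On $S$, let $I=\int_0^sq\,ds=\int(b\,dx+v\,dY)$. There $P=(1-\mu)Y-\mu b+\frac12\mu^2$, and integration by parts gives
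\begin{equation}\label{eqn:XiS}
\Xi=(\mu-1)\int_{Y_c}^Yx\,dY+\mu(bx-I)+\tfrac13vr^2\qquad\text{on }S.
\end{equation}

\begin{lemma}\label{lem:Xi}
Along a level curve of $P$ on which $m$ is positive and increasing, $\Xi$ strictly decreases. Moreover, $\Xi=0$ on the axis, $\Xi\to0$ as $y\to-\infty$ in infinite depth, and $\Xi\ge0$ at the points of $\Gamma$ where $u+\mu\ge0$.
\end{lemma}

\begin{proof}
The first claim holds because $v/r=(1+m^2)^{-1/2}$. The second is clear, and the third follows from the exponential decay of $v$ and $\nabla P$.

If $u+\mu\ge0$ at a point of $\Gamma$, then $u+\mu>0$ on the preceding part of $\Gamma$, by Lemma~\ref{lem:nodal}. On that part $d\Xi=-x\,dP$. We have $dP=(u+\mu)u_x\,dx\le0$ on the bed and $dP=(u+\mu)v_x\,dy\le0$ on $\alpha=\pi$. So $\Xi$ increases from $0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:graph}}\label{sec:graph}

\subsection{The flow below a slow crest}

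The zero set of $U$ is a locally finite union of analytic arcs. If we follow such arcs keeping the set $\{U>0\}$ on the right, then $V$ strictly decreases, by the Cauchy--Riemann equations. Also $dp=-v\,dV$ along them, by \eqref{eqn:p}, so $p$ strictly increases. Since $p=0$ on $S$, we conclude:
\begin{equation}\label{eqn:noarc}
\text{no such path joins two points of $S$.}
\end{equation}

Suppose that $q_c<1$, so that $U>0$ at the crest. Consider the component of $\{U>0\}$ in $R$ adjacent to the crest, and follow its boundary from the crest along $S$. If we arrive at the trough, put $Y_0=Y_t$ and $R_0=R$. Otherwise the boundary leaves $S$ at some $Y=Y_0$, where $b=1$ and hence $Y_0\ge\frac12$. It continues along a path $\gamma$ in $\{U=0\}$, on which $p>0$. This path is bounded, and by \eqref{eqn:noarc} it ends on the axis or on $\Gamma$. In this case let $R_0$ be the part of $R\setminus\gamma$ adjacent to the crest.

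\begin{lemma}\label{lem:top}
Let $q_c<1$. Then $p\ge0$ in $R_0$, and $b$ is nondecreasing on $[Y_c,Y_0]$ with $q_c\le b\le1$. If in addition $b<1$ at some point of $S$ with $Y>Y_0$, then
\begin{equation}\label{eqn:loss}
x-I<0.208\qquad\text{at the point of $S$ where $Y=\tfrac12$.}
\end{equation}
\end{lemma}

\begin{proof}
The function $U$ is even across the axis. On the rest of $\partial R_0$ it is nonnegative, because it decreases along $\Gamma$. So $U>0$ in $R_0$, and also on the parts of the axis and of $\Gamma$ that bound $R_0$, apart from their endpoints on $\gamma$ or $S$.

At a critical point of $p$, \eqref{eqn:p} gives $w\ne0$ and $\nabla^2p=-2U/|w|^2$. Hence $p$ has no local minimum where $U>0$. By reflection this applies on the vertical sides as well. On the bed $p_y=-1$, and in infinite depth $p\to\infty$ as $y\to-\infty$. Therefore $p\ge0$ in $R_0$, and \eqref{eqn:surface} gives $b'\ge0$ on $[Y_c,Y_0]$.

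Now suppose that $U>0$ at a point of $S$ beyond $Y_0$. If $\gamma$ ended on $\Gamma$, then $U\le0$ on the boundary of $R\setminus\overline{R_0}$ outside $S$. A component of $\{U>0\}$ in that region would be bounded by arcs of $S$ and by paths in $\{U=0\}$, contradicting \eqref{eqn:noarc}. So $\gamma$ ends on the axis, where $V=0$, and hence $V\ge0$ on $\gamma$. On $S\cap\partial R_0$ we have $\partial_nV=-\partial_sU\ge0$. The Hopf lemma now gives $V\ge0$ in $R_0$. In other words, $x\le v$ on $[Y_c,Y_0]$.

On this interval put $Z=x-bv$ and $J=bx+\frac13v^3-I$. Both vanish at the crest, and
\[
Z\le(1-b)v,\qquad Z'=\Big(\frac{b^2}v-v\Big)b',\qquad J'=Zb'.
\]
Where $Z>\frac14$, we have $v>\frac1{4(1-b)}\ge b$, so $Z'\le0$. Where $Z>\frac25b$, we have $v>\frac{2b}{5(1-b)}$, so
\[
\frac{b^2}v-v<\frac52b(1-b)-\frac25b(1+b)=2.1\,b-2.9\,b^2<\frac25 ,
\]
and $(Z-\frac25b)'\le0$. Therefore $Z\le Z_+(b):=\min(\frac25b,\frac14)$. Since $Z_+$ is nondecreasing,
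\[
J+(1-b)Z\le\int_0^1Z_+\,db=\frac{11}{64}.
\]
At $Y=\frac12$ we have $b^2+v^2=1$, whence
\[
x-I=J+(1-b)Z+\tfrac13(1-b)(2b-1)v\le\frac{11}{64}+\frac13\cdot\frac18\cdot\frac{\sqrt3}2<0.208.\qedhere
\]
\end{proof}

\subsection{A bound on the curvature}

In this subsection $q_c$ is arbitrary. By Lemma~\ref{lem:top}, every Stokes wave has $b>0$ on the part of $S$ where $q<1$. The function $\rho=\phi_2/v$ is analytic and even across the axis, above the bed. Let $\O$ be the subset of $\overline R\setminus\Gamma$ where $\rho>0$.

\begin{lemma}\label{lem:hopf}
The closure of $\O$ is compact and disjoint from $\Gamma$. Moreover, $\phi_1>0$ at every point of $\overline R\setminus\Gamma$ where $\rho=0$.
\end{lemma}

\begin{proof}
Consider the holomorphic function $Q=\phi z_\alpha^2$. By \eqref{eqn:lambda}, $\Im Q=-|z_\alpha|^2v/q^2$ on $S$. Also $\Im Q=0$ on the vertical sides, $\Im Q\le0$ on the bed, and $\Im Q\to0$ as $\beta\to-\infty$. Hence $\Im Q<0$ in $R$. So $\phi\neq0$ there, and
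\[
A:=\arg\phi=\arg Q+2\theta,\qquad -\pi<\arg Q<0,
\]
is harmonic, with $-\pi<A<2\theta$. The same bounds hold on $S$ between the crest and the trough.

We claim that $A<\pi$. Otherwise, since $\theta$ vanishes on the rest of the boundary and at infinity, $A$ has a maximum in $[\pi,2\pi)$ at a point of $S$. There $b<0$, so $q\ge1$. Also $\phi_2\le0$, so $\lambda\ge1/(2|b|)\ge1/(2q)$ by \eqref{eqn:surface}. Since $\dot A=0$, the quotient $\dot\phi/\phi$ is real, and it equals $DA$. We differentiate the first identity in \eqref{eqn:lambda}, using $\dot w/w=v/q^2+i\dot\theta$ and $\Re(\phi\bar w^2)=b+\lambda q^2$, and obtain
\[
v\,DA=-\frac{v^2}{q^2}-(b+2\lambda q^2)\dot\theta .
\]
Here $b+2\lambda q^2\ge q-|b|\ge0$ and $\dot\theta=b/q^2+\lambda+\frac12\ge\frac12-\frac1{2q}\ge0$. So $DA<0$, which is impossible at a maximum.

Thus $|A|<\pi$. Off the axis, $\rho=0$ therefore implies $\phi_1>0$. On the axis we have $\partial_x\Im Q<0$, by the Hopf lemma or, at the crest, by Lemma~\ref{lem:nodal}. This says that $\rho v_x-2\phi_1\theta_x<0$. Since $\theta_x\ge0$, again $\rho=0$ implies $\phi_1>0$.

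Finally, on $\Gamma$ and at infinity, $\theta=0$ and $\phi_1=v_x-\frac12\le-\frac12$. So $-\pi<A<-\pi/2$ at nearby points of $R$, and $\rho<0$ at these points.
\end{proof}

\begin{proposition}\label{prop:curv}
At every point of $S$ where $b\ge0$,
\begin{equation}\label{eqn:curv}
b'\ge-\frac12+\frac8{q^2+16b}.
\end{equation}
\end{proposition}

\begin{proof}
We first show that
\[
T:=u+\frac{\phi_1}\rho\ge8\qquad\text{in }\O .
\]
If $\O$ is not empty, then $T$ attains a minimum in $\O$, by Lemma~\ref{lem:hopf}. Fix a point of $\O$ off the axis, let $\sigma$ be the value of $T$ at that point, and put
\[
G=\phi(\bar w+\sigma),\qquad F=-\Im G=\phi_2(T-\sigma).
\]

\emph{Interior points.} By \eqref{eqn:dw}, $G_{\bar z}=-i|\phi|^2$, and so
\[
\nabla^2F=4\Re(\phi_z\bar\phi),\qquad F_z=\tfrac i2\big(\phi_z(\bar w+\sigma)-\tfrac i2\phi-i|\phi|^2\big).
\]
At the chosen point, $\bar w+\sigma=\bar\phi/\rho$ and $F_z=\phi_2T_z$. Eliminating $\phi_z$ gives $\nabla^2F=-2\rho\phi_2(1+2T_y)$, that is,
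\[
\nabla^2T+\frac2{\phi_2}\nabla\phi_2\cdot\nabla T+4\rho T_y=-2\rho .
\]
On the axis this becomes $3T_{xx}+T_{yy}+(2\rho_y/\rho+2v_{xy}/v_x+4\rho)T_y=-2\rho$. So the minimum lies on $S$.

\emph{Surface points.} On $S$ put $t=q^2+2\sigma b$ and $f=\lambda t+\sigma$. By \eqref{eqn:lambda},
\[
G=1-\sigma\lambda+fw/q^2,\qquad F=-fv/q^2 .
\]
At the chosen point $f=0$. Hence $t(1+2\lambda b)=q^2$, and there
\begin{equation}\label{eqn:contact}
\phi_2=\frac vt,\qquad t>0,\qquad \lambda=-\frac\sigma t,\qquad |\phi|^2=\frac{t+\sigma^2}{t^2}.
\end{equation}
Since $D\phi=i\dot\phi$, \eqref{eqn:dw} gives $DG=i\dot G-2|\phi|^2w$. Therefore $DF=v\big(2|\phi|^2-(\Re G)'\big)$. At the chosen point we also have
\[
t'=2-\sigma+\frac{2\sigma^2}t,\qquad f'=-\frac{q^2}tT',\qquad (\Re G)'=-\frac{\sigma^2t'}{t^2}+\Big(\frac b{q^2}-\frac\sigma t\Big)f' .
\]
Combining these with $DF=\phi_2\,DT$, we arrive at
\begin{equation}\label{eqn:DT}
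DT=\frac{2(t+\sigma^2)^2-\sigma^3t}{t^2}+\Big(b-\frac{\sigma q^2}t\Big)T' .
\end{equation}
By continuity, \eqref{eqn:DT} and the inequality $t>0$ also hold at the crest, if it lies in $\O$.

At the minimum of $T$ we have $DT\le0$, and the last term of \eqref{eqn:DT} is nonnegative. Indeed, $T'=0$ unless the point is the crest. At the crest $T'\ge0$, and the coefficient is $q^2(q+\sigma)/t$, which is positive because $t=q(q+2\sigma)>0$. Thus
\[
\sigma^3t\ge2(t+\sigma^2)^2 .
\]
The right side is positive and at least $8\sigma^2t$. So $\sigma\ge8$, as claimed.

Now take a point of $S$ with $b\ge0$ and $v>0$. If $\phi_2>0$, then \eqref{eqn:contact} gives $-\lambda=T/(q^2+2bT)\ge8/(q^2+16b)$. If $\phi_2\le0$, then \eqref{eqn:surface} gives $b>0$ and $-\lambda\ge1/(2b)\ge8/(q^2+16b)$. Since $b'=-\lambda-\frac12$, this proves \eqref{eqn:curv}. It extends to the crest and the trough by continuity.
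\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}(i)]
Let $Y_*$ be the first zero of $b$, and put $\tau=q^2+16b$. On $[Y_c,Y_*]$, \eqref{eqn:curv} reads
\begin{equation}\label{eqn:tau}
\tau'\ge128/\tau-6 .
\end{equation}
Since $b'(Y_*)\le0$, \eqref{eqn:curv} also gives $Y_*\ge8$.

Suppose that $Y_*\le10$. Then $\tau(Y_*)\le20$. Since $\tau'>0$ whenever $\tau<64/3$, we have $\tau\le20$ on all of $[Y_c,Y_*]$. In particular $16q_c\le20$, so $Y_c<0.8$. Hence
\[
Y_*\le Y_c+\int_0^{20}\frac{\tau\,d\tau}{128-6\tau}=Y_c+\frac{32}9\log16-\frac{10}3<7.4 .
\]
This is a contradiction. So $q^2=2Y>20$ at every zero of $b$.
\end{proof}

For later use we note that
\begin{equation}\label{eqn:lip}
b\ge\tfrac7{16}q\qquad\text{on the part of $S$ where }q\le1 .
\end{equation}
Indeed, $\tau>8q$ at the crest. At a first point where $\tau=8q\le8$, \eqref{eqn:tau} would give $\tau'\ge10/q>(8q)'$, which is impossible. So $16b\ge8q-q^2\ge7q$.

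\subsection{Excluding vertical tangents}\label{sec:ridge}

\begin{proof}[Proof of Theorem~\ref{thm:graph}(ii)]
Suppose that $q_c<1$ and that $b$ vanishes somewhere on $S$. Let $Y_1$ be its \emph{last} zero. Then $b'(Y_1)\ge0$, and $b>0$ on $(Y_1,Y_t]$. By part (i), $Y_1>10$. By Lemma~\ref{lem:top}, $Y_1>Y_0$, so \eqref{eqn:loss} holds. We use Section~\ref{sec:flux} with
\[
\varepsilon=1/Y_1\le0.1,\qquad \mu=1/(1-\varepsilon).
\]

\emph{Step 1: a comparison function.} Let
\[
\hat b=1-\varepsilon Y,\qquad \hat v=\sqrt{2Y-\hat b^2},\qquad \hat r^2=\hat v^2+(\mu-\hat b)^2 .
\]
The function $\hat v$ is defined on $[\hat Y,Y_1]$, where $\hat Y\in(0,\frac12)$ is its zero. Put
\[
E(Y)=\int_{\hat Y}^Y\hat v\,dY-\frac{\hat v\hat r^2}{3\mu}.
\]
From $\hat v\hat v'=1+\varepsilon\hat b$ and $(\hat r^2)'=2\mu$ we find
\[
E'=\frac{(\mu-\hat b)(2-\mu-\mu\hat b)}{3\mu\hat v}.
\]
So $E'$ changes sign at most once, and then from negative to positive.

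Write $q_1^2=2Y_1$ and $a=\varepsilon q_1$, so that $a^2=2\varepsilon$. Then
\[
\int_{\hat Y}^{Y_1}\hat v\,dY=\frac{q_1^3}{2a^3}\big((1+a^2)\arctan a-a\big)\ge q_1^3\Big(\frac13-\frac{a^2}{15}+\frac{a^4}{35}-\frac{a^6}{63}\Big).
\]
At $Y_1$ we have $\hat v=q_1$ and $\hat r^2=q_1^2+\mu^2$. Therefore
\[
\frac{E(Y_1)}{q_1}\ge\frac25+\frac{8\varepsilon}{35}-\frac{16\varepsilon^2}{63}-\frac1{3(1-\varepsilon)}
\ge\frac1{15}-\Big(\frac{10}{27}+\frac8{315}-\frac8{35}\Big)\varepsilon>0.0499 .
\]
Since $q_1\ge\sqrt{20}$ and $E(\hat Y)=0$, we conclude that
\begin{equation}\label{eqn:E}
E(Y_1)>0.223,\qquad E\le E(Y_1)\quad\text{on }[\hat Y,Y_1].
\end{equation}

\emph{Step 2: a level curve of $P$.} On $S$ we have $P=\frac12\mu^2-\mu(\varepsilon Y+b)$. So $P=P(Y_1)$ exactly at the points where $b=\hat b$. At such a point $v=\hat v$ and $r=\hat r$, and \eqref{eqn:XiS} becomes
\begin{equation}\label{eqn:Xi1}
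\frac\Xi\mu=\frac{\hat v\hat r^2}{3\mu}-\int_{Y_c}^Y\big(q\,ds-\hat b\,dx\big).
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn:CS}
q\,ds-\hat b\,dx\ge\hat v\,dY\qquad\text{on $S$, for }\hat Y\le Y\le Y_1 .
\end{equation}

At $Y_1$ we have $m>0$ and $P'\le-\mu\varepsilon<0$. By \eqref{eqn:CR}, the level curve of $P$ through this point is transversal to $S$, and $m$ increases along it into $R$. We follow it. The critical points of $P$ in $R$ are isolated. At each of them an even number of level arcs meet, and $m$ alternately increases and decreases along these arcs. So we can always continue with $m$ strictly increasing. Since $P$ is analytic on $\overline R$, the resulting path either ends on $\partial R$ or tends to infinity. Along it $u+\mu>0$, and $\Xi$ strictly decreases by Lemma~\ref{lem:Xi}.

\emph{Step 3: the end of the path.} Suppose that the path ends on $S$, at some $Y_2$ strictly between the crest and the trough. Then $b=\hat b$ at $Y_2$. For $Y>Y_1$ we have $b>0>\hat b$, and $Y_2\neq Y_1$ because $m$ has increased. So $\hat Y<Y_2<Y_1$. Now \eqref{eqn:E}, \eqref{eqn:Xi1} and \eqref{eqn:CS} give
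\[
\Xi(Y_1)-\Xi(Y_2)\le\mu\big(E(Y_2)-E(Y_1)\big)\le0 ,
\]
which contradicts the strict decrease of $\Xi$.

Hence the path ends on the axis, on $\Gamma$ or at infinity, and $\Xi(Y_1)>0$ by Lemma~\ref{lem:Xi}. We split the integral in \eqref{eqn:Xi1} at $Y=\frac12$. On the first part we use $\hat b\le1$, $dx\ge0$ and \eqref{eqn:loss}. On the second part we use \eqref{eqn:CS}. The result is
\[
E(Y_1)<0.208+\int_{\hat Y}^{1/2}\hat v\,dY .
\]
Since $\hat v\hat v'\ge1$ and $\hat v(\frac12)^2<\varepsilon$, the last integral is at most $\frac13\varepsilon^{3/2}<0.011$. So $E(Y_1)<0.219$, contradicting \eqref{eqn:E}.
\end{proof}

\section{Proof of Theorems~\ref{thm:exist} and \ref{thm:limit}}\label{sec:exist}

\subsection{A priori estimates}

Fix $h$ and $\ell_*$, and consider Stokes waves with $q_c<1$ and $\ell\le\ell_*$. Positive constants $c$ and $C$ depend only on $h$ and $\ell_*$ unless we say otherwise. By Theorem~\ref{thm:graph}, these waves are graphs, $\theta<\pi/2$, and \eqref{eqn:curv} holds on all of $S$. Since $\psi_x\le0$, we have $\psi\ge0$ for $y\ge y_t$.

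To bound the height, we take $\mu=1$ in Section~\ref{sec:flux} and compute $M$ at the trough in two ways. Integrating along $S$ gives $M=\frac12\ell-I_t$. Along the line $y=y_t$ we have $dM=(\frac12U^2-\frac12v^2+\psi-Y_t)\,dx\ge-q_t^2\,dx$, because $v\le q_t$ by the maximum principle. So
\[
\tfrac13(q_t^3-q_c^3)\le I_t\le\ell(q_t^2+\tfrac12),
\]
and therefore
\begin{equation}\label{eqn:height}
q_t\le C,\qquad I_t\le C\ell .
\end{equation}

Let $d_*=\min(1,\pi h/\ell_*)\le d$. The harmonic function $x_\alpha=y_\beta$ is positive, is even across the bed, and has mean $\ell/\pi$ on horizontal lines. By Harnack's inequality,
\begin{equation}\label{eqn:harnack}
c\ell\le x_\alpha\le C\ell\qquad\text{for }\beta\le-d_*/2 .
\end{equation}
In particular the trough lies at least $c\ell$ above the bed. It lies at most $h$ above the bed, so the maximum principle gives
\begin{equation}\label{eqn:beta}
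-\beta\ge\pi(y_t-y)/\ell\qquad\text{for }y\le y_t .
\end{equation}

\begin{lemma}\label{lem:reg}
Let $0<\delta<1$ and suppose that $\max(q_c,\ell)\ge\delta$. On the part of the surface where $q\ge\delta$, the function $|z_\alpha|/\ell$ is bounded above and away from zero, and each $\alpha$ derivative of $z_\alpha/\ell$ is bounded. The bounds depend only on $\delta$, $h$, $\ell_*$ and the order of the derivative.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $\delta$. The length of $S$ is at most $\ell+Y_t$ and at most $I_t/q_c$. So it is at most $C\ell$, by \eqref{eqn:height}.

\emph{The upper bound.} By \eqref{eqn:surface} and \eqref{eqn:curv},
\[
\frac{d\sin\theta}{dx}=\frac{\dot\theta}q\le\frac1{q^2}+\frac1{2q}\le C\qquad\text{where }q\ge\delta/4 .
\]
We claim that at each point where $q\ge\delta/2$, a disk of radius $c\ell$ touches the surface from inside the fluid. If $q_c\ge\delta/4$, this follows by comparing $\sin\theta$ on the surface and on a semicircle. If $q_c<\delta/4$, then $\ell\geq\delta$, and \eqref{eqn:lip} shows that the point has $x\ge c$. A small disk then lies over $0<x<2\ell$ and below all points of the surface where $q<\delta/4$. So the same comparison applies.

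The vertical column below this disk lies in the fluid. We apply Harnack's inequality to the positive harmonic function $-\beta$ along the column, starting from \eqref{eqn:beta}. This gives $-\beta\ge c$ at the center of the disk. The Hopf lemma then gives $|\nabla\beta|\ge c/\ell$ at the point of contact. That is, $|z_\alpha|\le C\ell$ where $q\ge\delta/2$.

\emph{The lower bound.} Put $H=z_\alpha/\ell$ and $\Psi=\psi/\ell$. In the variables $(\alpha,\beta)$,
\[
-\nabla^2\Psi=\ell|H|^2,\qquad \Psi=0\quad\text{and}\quad-\Psi_\beta=q|H|\quad\text{on }\beta=0 .
\]
The harmonic function $\psi+\frac12(y-y_c)^2$ is $O(\ell^2)$ on $\beta=0$, and by \eqref{eqn:height} the mean of its $\beta$ derivative is $O(\ell)$. Hence $\Psi$ is bounded for $-d_*\le\beta\le0$.

Take a point with $q\ge\delta$. By the upper bound, $q\ge\delta/2$ on an $\alpha$ interval of fixed length around it. The subharmonic function $|H|$ is bounded on this interval and bounded in $L^1$ on $\beta=0$. So it is bounded in a half disk of fixed radius. There $\Psi$ is bounded in $C^{1,1/2}$, and hence $|H|$ is bounded in $C^{1/2}$ on the diameter.

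Next, $\Re(1/H)>0$, and the mean of $1/H$ on horizontal lines is bounded, by \eqref{eqn:harnack}. Kolmogorov's weak type inequality for conjugate functions gives
\begin{equation}\label{eqn:weak}
\operatorname{meas}\{\alpha\in(-\pi,\pi):|H(\alpha)|<\epsilon\}\le C\epsilon\qquad\text{for all }\epsilon>0 .
\end{equation}

Suppose that $|H|\to0$ at such points along a sequence of waves. Passing to a subsequence, we obtain a limit in a half disk centered at some $\alpha_0$. In the limit, the nonnegative function $-\Psi_\beta(\cdot,0)$ vanishes at $\alpha_0$, and subharmonicity gives $|H|\le C|\alpha+i\beta-\alpha_0|^{1/2}$. The pointwise Schauder estimate then shows that $\Psi_\beta$ is differentiable at $\alpha_0$. Since $-\Psi_\beta(\cdot,0)$ has a minimum there, it is $o(|\alpha-\alpha_0|)$. This contradicts \eqref{eqn:weak}, which passes to the limit with $|H|=-\Psi_\beta/q$.

\emph{Higher derivatives.} We apply both bounds with $\delta/2$ in place of $\delta$. Then $\log|H|$ is locally bounded in $C^{1/2}$, and so is its conjugate $-\theta$. The Schauder estimates bound $\Psi_\beta$, and hence $|H|=-\Psi_\beta/q$, in $C^{1,1/2}$. Iteration completes the proof.
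\end{proof}

\subsection{Waves with a prescribed crest speed}

\begin{proposition}\label{prop:bif}
Let $0<q_c<1$ and $q_c^2<(1+q_c)h$. Let $k$ be the positive root of $q_c^2k=(1+q_c)\tanh kh$, where $\tanh kh=1$ if $h=\infty$. Then for every $\ell>\pi/k$ there is a Stokes wave with half period $\ell$, conformal mean depth $h$ and crest speed $q_c$.
\end{proposition}

\begin{proof}
Let $X$ be the space of odd, $2\pi$ periodic functions of class $C^{1,1/2}$. Let $\Cd$ be the periodic Hilbert transform for the strip, so that $\Cd e^{ij\alpha}=-i\coth(jd)e^{ij\alpha}$ for $j\ne0$. Given $\ell>0$ and $\theta\in X$ with $|\theta|<\pi/2$, we define on $\beta=0$
\[
z_\alpha=\kappa\exp(-\Cd\theta-i\theta),\qquad z(0)=-\tfrac i2q_c^2,\qquad q=\sqrt{-2y},
\]
where $\kappa>0$ is chosen so that $x(\pi)=\ell$. Then $z$ extends to the strip as in Section~\ref{sec:prelim}.

The conditions on $\psi$ other than Bernoulli's law determine it up to a multiple of $\beta$. As in \cite{CV,CSV}, they give
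\begin{equation}\label{eqn:W}
W:=-\psi_\beta|_{\beta=0}=\text{const.}+\frac\ell\pi y+y\,\Cd y_\alpha-\Cd(yy_\alpha).
\end{equation}
We fix the constant by requiring $W(0)=q_c|z_\alpha(0)|$. Let $\U$ be the open set of $(\ell,\theta)$ for which $|\theta|<\pi/2$, $y<0$ and $W>0$. Define $\Tm\colon\U\to X$ by
\[
-\Cd\,\Tm(\ell,\theta)=\log(W/q)-\text{(its mean)}.
\]
At a fixed point $\theta=\Tm(\ell,\theta)$, the function $\log(W/q)-\log|z_\alpha|$ is constant and vanishes at $\alpha=0$. So fixed points solve \eqref{eqn:stream}.

The map $\Tm$ is real analytic. By the Schauder estimates for $\psi$, it gains one derivative. Hence it is compact on bounded sets on which $\ell$, $\pi/2-|\theta|$, $-y$ and $W$ stay away from zero. We have $\Tm(\ell,0)=0$ and
\[
\Tm_\theta(\ell,0)\sin j\alpha=\frac{1+q_c}{q_c^2}\,\frac{\tanh(j\pi h/\ell)}{j\pi/\ell}\,\sin j\alpha .
\]
So a simple eigenvalue crosses $1$ transversally at $\ell=\pi/k$.

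Let $K$ be the cone of $\theta\in X$ that are nonnegative on $(0,\pi)$. The value $\ell=\pi/k$ is the only one at which $\Tm_\theta(\ell,0)$ fixes a nonzero element of $K$, and one half of the local bifurcating curve lies in $K$. By Lemma~\ref{lem:nodal}, a nonzero solution in $K$ is a Stokes wave, with $\theta_\alpha(0)>0>\theta_\alpha(\pi)$. So it is an interior point of $K$.

These are the hypotheses of the analytic global bifurcation theorem in a cone \cite[Theorems~9.1.1 and 9.2.2]{BT}; see also \cite[Section~3]{CSV}. Its conclusion is that the half curve extends to a continuous curve of nonzero solutions in $K$ that is contained in no compact subset of $\U$.

Suppose that $\ell\le\ell_*$ along this curve. Lemma~\ref{lem:reg} with $\delta=q_c$ applies on the whole surface. It bounds $\theta$ in $C^2$ and gives $W\ge c\ell$, with constants that depend on $q_c$. Moreover $y-y_c=O(\ell\|\theta\|_X)$ in $C^{2,1/2}$. The last two terms of \eqref{eqn:W}, taken together, do not change when a constant is added to $y$. So $W/W(0)-1$ and $q/q_c-1$ are $O(\ell\|\theta\|_X)$ in $C^{1,1/2}$. Thus $\|\theta\|_X\le C\ell\|\theta\|_X$, and $\ell$ is bounded away from zero.

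The curve is therefore precompact in $(0,\infty)\times X$. Each limit point satisfies $W>0$ and $y<0$, and it is either trivial or, by Lemma~\ref{lem:nodal}, a Stokes wave with crest speed $q_c<1$. By Theorem~\ref{thm:graph}(ii) it has $|\theta|<\pi/2$, so it lies in $\U$. This is a contradiction. Hence $\ell$ is unbounded along the curve, and it takes every value greater than $\pi/k$.
\end{proof}

\subsection{The limit of vanishing crest speed}

We use the following special case of a theorem of V\u{a}rv\u{a}ruc\u{a} and Weiss \cite[Theorem~A]{VW}. Suppose that $\psi$ solves \eqref{eqn:stream}, with $\omega\ge0$, near a stagnation point at the origin. Suppose that the fluid lies below a Lipschitz graph which is smooth away from the origin, and that $\psi>0$ and $|\nabla\psi|^2\le C|y|$ in the fluid near the origin. Then the graph is $C^1$ up to the origin from each side, with slopes $\pm1/\sqrt3$.

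\begin{proof}[Proof of Theorem~\ref{thm:limit}]
We may assume that $q_c<1$ along the sequence. Now $\ell$ is fixed.

\emph{Step 1: the waves do not flatten.} By \eqref{eqn:surface} and \eqref{eqn:curv}, $\partial_nv=(1+b')v/q\ge v/(2q)$ on $S$. Let $\chi$ be the product of $\sin(\pi x/\ell)$ and a cutoff function of $y$ that equals $1$ for $y\ge y_t$ and vanishes for $y\le y_t-c\ell$. Since $|\nabla\chi|^2\ge\nabla(\chi^2/v)\cdot\nabla v$, integration over the half period gives
\[
\int_S\frac{\chi^2}{2q}\,ds\le\iint|\nabla\chi|^2\,dx\,dy\le C .
\]
As $q$ increases with $x$, it follows that $q\ge cx^3$ on $S$.

\emph{Step 2: convergence.} By \eqref{eqn:lip} the surfaces are uniformly Lipschitz graphs where $q\le1$. By Step~1 and Lemma~\ref{lem:reg} they are uniformly smooth curves away from the crests. So a subsequence converges uniformly, and smoothly away from the crests, to a curve whose crest is at the origin and on which $y<0$ for $0<x\le\ell$. The conformal maps converge to the conformal map of the limiting region, so $\ell$ and $h$ are preserved. The stream functions are bounded for $-d_*\le\beta\le0$, as in the proof of Lemma~\ref{lem:reg}, and a further subsequence converges. The limit solves \eqref{eqn:stream} and the condition at the bottom. It is analytic away from the crest, and $b\ge0$ on $S$. The Hopf lemma gives $v>0$ between the crest and the trough, as in Lemma~\ref{lem:nodal}.

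For each wave of the sequence, Lemma~\ref{lem:top} gives
\[
|\nabla\psi|^2\le2Y\qquad\text{in }R_0\cap\{y\ge y_t\}.
\]
Since $|\nabla\psi|\ge1$ on $\gamma$, the set $R_0$ contains the whole cap $\{Y<\min(\frac12,Y_t)\}$. By Step~1, $Y_t\ge c$. So the limit satisfies $|\nabla\psi|^2\le2|y|$ near the crest. Also $\psi>0$ in the fluid there, because $\psi$ is nonnegative and strictly superharmonic.

\emph{Step 3: the limit has no vertical tangent.} Suppose that it has one, and let $Y_1$ be the last zero of $b$. The inequalities \eqref{eqn:curv} and \eqref{eqn:lip} pass to the limit, so the proof of Theorem~\ref{thm:graph}(i) gives $Y_1>10$. Along the sequence $b(Y_1)\to0$, whereas $b\ge\frac7{16}$ on $[\frac12,Y_0]$, by \eqref{eqn:lip} and Lemma~\ref{lem:top}. So eventually $Y_1>Y_0$ and $b(Y_1)<1$. Hence \eqref{eqn:loss} holds along the sequence, and it holds in the limit with a weak inequality.

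The argument of Section~\ref{sec:ridge} now applies to the limit. The only new possibility is that the path tends to the crest. But $\Xi$ is continuous and vanishes there, so we reach the same contradiction.

The limiting surface is therefore a Lipschitz graph, analytic away from the crests. The theorem of V\u{a}rv\u{a}ruc\u{a} and Weiss gives the corner of $120^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Fix $\ell$ and $h$. The root $k$ in Proposition~\ref{prop:bif} tends to infinity as $q_c\to0$. So there is a Stokes wave with half period $\ell$ and conformal mean depth $h$ for every sufficiently small $q_c$. Theorem~\ref{thm:limit} applies to a sequence of these waves. The limiting profile strictly decreases from crest to trough, so its minimal period is $2\ell$.
\end{proof}

\section{Extensions}\label{sec:ext}

We close with three questions that are not settled here.

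\paragraph{The gaps.}
Our waves are joined to laminar flows by varying the wavelength. We do not prove that at a \emph{fixed} wavelength the self-intersecting solutions of \cite{DH1,DH2} connect the touching waves to an extreme wave. Theorems~\ref{thm:graph} and \ref{thm:limit} do show that any branch of Stokes waves which approaches stagnation at the crest must first leave the gaps and cease to overhang.

\paragraph{The threshold.}
We do not expect the constants in Theorem~\ref{thm:graph} to be optimal. The speed $g/\omega$ is natural, however. It is the crest speed of the flow $\psi=-\frac12\omega x^2-(g/\omega)y+\text{const.}$, in which the fluid falls freely along parabolas, and $U$, $V$ and $p$ measure the departure from that flow.

\paragraph{Other vorticities.}
We have used the constancy of the vorticity through the holomorphic functions $U-iV$ and $\phi$. It would be interesting to know whether a slow crest prevents overhanging for adverse vorticity that is not constant.

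\end{document}
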